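\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}
\renewcommand{\SS}{{\mathbb S}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\W}{{\mathbb W}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\ps}[1]{[\![#1]\!]}
\newcommand{\ls}[1]{(\!(#1)\!)}
\newcommand{\cl}[1]{\langle #1\rangle}
\newcommand{\lra}{\longrightarrow}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
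\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{convention}[thm]{Convention}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Cannibalistic classes and string bordism]{Cannibalistic classes and the splitting of $K(2)$-local string bordism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 55N34; Secondary 55N22, 55P42, 57R20}

\begin{abstract}
We give a closed formula for the cannibalistic classes of string bundles at the prime 2. At the primes 2 and 3 we construct a section of the $K(2)$-local Witten orientation and split $K(2)$-local string bordism into suspensions of $TMF$ and of $TMF$ with level structures.
\end{abstract}

\maketitle

\section{Introduction and statement of results}
A Thom class $\tau$ is seldom fixed by a cohomology operation $\psi^g$. The quotients $\theta^g=\psi^g(\tau)/\tau$, known as cannibalistic classes, describe the action of the operations on the homology of a Thom spectrum. The classical splitting theorems start from such a description. In the unoriented case the cohomology is free over the Steenrod algebra, and $MO$ is a wedge of Eilenberg-MacLane spectra. In the spin case one is led to the splitting of Anderson, Brown and Peterson \cite{ABP}, whose first projection is the Atiyah-Bott-Shapiro orientation.

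This paper treats string bordism at chromatic height two. The Thom class is the Witten orientation $\tau:MString\to TMF$ of \cite{AHS,AHR}, and the operations are the elements $g$ of the Morava stabilizer group acting on $E=E_2$. At the prime 2, Laures and Olbermann \cite[Corollary 4.6]{LO} proved
\begin{equation}\label{LOformula}
(\theta^g)^2=c^*(q_0^g\,\theta^g_\C)\,r^{\det(g)-1}.
\end{equation}
In this formula $c$ denotes complexification, $\theta^g_\C$ belongs to the complex orientation, and $r=c^*r_U$, where $r_U$ is the quotient of the two orientations of $MU\langle6\rangle$. The class $q_0^g\in E^0BSU$ is defined implicitly, and its closed form was left open. They also conjectured a $K(2)$-local splitting of $MString$ with $TMF$ and its variants with level structure among the summands. We solve both problems.

The first result removes the square and the unknown class from \eqref{LOformula}. Let $x$ and $\bar x$ be the Euler classes of a line bundle and of its conjugate, and let $z$ be the logarithm of $x$. Write $\sigma$ for the Weierstrass sigma function, $\Delta$ for the discriminant and $\partial$ for the Serre derivative. If $\cl f$ denotes the multiplicative class of spin bundles with characteristic series $f$, then (Theorem \ref{theta})
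\begin{equation}\label{closed}
\theta^g=r^{n}\left\langle e^{\kappa_gz^2}\,\frac{\psi^g\sigma(z)}{\sigma(z)}
\left(\frac{-x\bar x}{\sigma(z)^2}\right)^{n}\right\rangle ,
\end{equation}
where
\begin{equation}\label{kappa}
n=\frac{\det(g)-1}{2},\qquad
\kappa_g=\frac{\det(g)}{24}\,\frac{\partial(\psi^g\Delta)}{\psi^g\Delta}.
\end{equation}
The class $q_0^g$ itself is computed in Theorem \ref{q0}.

The second result is the splitting (Theorem \ref{split}). There are $K(2)$-local equivalences
\begin{align}
MString&\simeq\bigvee_{n\ge0}\Sigma^{64n}\bigl(TMF\vee TMF_0(3)\vee TMF_0(5)\bigr)&&\text{at }p=2,\label{split2}\\
MString&\simeq\bigvee_{n\ge0}\Sigma^{36n}\bigl(TMF\vee TMF_0(2)\bigr)&&\text{at }p=3,\label{split3}
\end{align}
whose first projection is the Witten orientation. This orientation has a unital section after $K(2)$-localization (Theorem \ref{section}). Moreover, $MString$ is $K(2)$-locally equivalent to $TMF\wedge BString_+$. The primes 2 and 3 are the interesting ones, since at all other primes $MString$ is a wedge of suspensions of $BP$ (see \cite{Hov}).

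Earlier splittings at these primes need an additional smash factor. Hovey and Ravenel \cite{HR} use a finite complex at the prime 3. Laures and Schuster \cite{LS} work $K(2)$-locally at 2 and use a periodic form of Ravenel's spectrum $T(2)$. The closest result is due to Tokic \cite{Tok}. For $p=2$ and a subgroup $H$ of index 4 in the stabilizer group, he splits $E^{hH}\wedge MString$ into suspensions of $TMF_0(3)$ and finds a section of $E^{hH}\wedge\tau$. He raises the problem of removing $E^{hH}$ from either statement. For the connective orientation $MString\to tmf$, surjectivity in homotopy is known by work of Hopkins, Mahowald and Devalapurkar \cite{Dev1}, and a $2$-local section would follow from several conjectures \cite{Dev2}. We do not settle the connective problem.

The proof of the splitting uses only the leading terms of the cannibalistic classes. They imply that the stabilizer group acts with finite isotropy on the scheme defined by the Morava $K$-homology of $MString$. Norms and transfers then turn functions on this scheme into maps from fixed point spectra of $E$ to $MString$. The equivalences \eqref{split2} and \eqref{split3} depend on choices, and no multiplicative property is claimed for them.

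\section{$TMF$ with level structures and multiplicative classes}
This section fixes the notation and collects the known results which we need. Let $p$ be 2 or 3, let $k=\F_{p^2}$, and consider the supersingular curve
$$C_0:\quad Y^2+Y=X^3\quad(p=2),\qquad Y^2=X^3-X\quad(p=3)$$
over $k$. Its Morava $E$-theory has coefficients $E_*=\W(k)\ps{u_1}[u^{\pm1}]$ with $|u|=2$. Put $\m=(p,u_1)$. We fix a graded Weierstrass equation for the universal deformation $C$ which lifts the equation of $C_0$. For $p=2$ we take
$$C:\quad Y^2+a_1XY+a_3Y=X^3,\qquad a_1=3u_1u,\quad a_3=(u_1^3-1)u^3.$$
The coordinate $x=-X/Y\in E^2\C P^\infty$ is a complex orientation. Set $\bar x=[-1](x)$ and $y=-u^2x\bar x$. The even functions on the formal group are the power series in $y$, over $E_0$ as well as over $k$.

Let $\G=\SS\rtimes\Gal(k/\F_p)$ be the extended stabilizer group. It acts by operations $\psi^g$, and $\lambda\in\Z_p^\times\subset\SS$ multiplies $u$ by $\lambda$. For $j\geq1$ the automorphisms with $g(t)\equiv t$ mod $t^{p^j}$ form an open normal pro-$p$ subgroup $U_j$ of $\G$. We will use the finite subgroups
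$$Z=\{\pm1\}\subset P\subset A\subset G.$$
Here $G$ is the automorphism group of the pair $(k,C_0)$, the group $A=G\cap\SS$ has order $24$ or $12$, and its normal subgroup $P$ is $Q_8$ for $p=2$ and cyclic of order 6 for $p=3$. Put $m=|P/Z|$. The group $G/Z$ acts faithfully on $k(X)\subset k\ls y$, and $P/Z$ acts by the translations $X\mapsto X+a$ with $a\in\F_m$. On $u^2$ mod $\m$ the group $A$ acts through a faithful character of $A/P$.

By \cite{Hew}, $G$ is a maximal finite subgroup of $\G$, and each finite $p$-subgroup of $\SS$ is isomorphic to a subgroup of $P$. It is in fact conjugate in $\SS$ to such a subgroup. This follows from the Skolem-Noether theorem, because $P$ is normalized by the uniformizer $1-g$ for any $g\in P$ of order $m$.

\begin{convention}
From now on all spectra, wedges, smash products and colimits are $K(2)$-localized. We write $M$ for $MString$. A spectrum $D$ is called \emph{even} if $K(2)_*D$ is concentrated in even degrees, and then we put $K_0D=\pi_0(E\wedge D)/\m$.
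\end{convention}

The following facts will be used freely.
\begin{enumerate}
\item If $D$ is even, then $\pi_*(E\wedge D)$ is the completion of a free module on even generators \cite[Section 8]{HSt}, and $K_0D$ is a discrete semilinear $\G$-module. The functor $K_0$ detects equivalences between even spectra. Likewise, $\pi_*/\m$ detects equivalences between $E$-modules on whose homotopy the sequence $p,u_1$ is regular.
\item For closed $H\subset\G$ there is an even $E_\infty$-ring $E^{hH}$ with
$$K_0E^{hH}=\Map_{cts}(\G/H,k),\qquad(\psi^hf)(g)=\psi^h(f(h^{-1}g)).$$
One has $E^{h\G}=S^0$ and $E^{hH}=\colim_jE^{hU_jH}$. The spectrum $E^{hU_j}$ is a Galois extension of $S^0$ with group $\G/U_j$, and its $H/U_j$-fixed points are $E^{hH}$ whenever $U_j\subset H$ \cite{DH,Rog}.
\item Homotopy fixed points of a finite group agree with homotopy orbits \cite{HSa}. So they commute with wedges and with smashing with a fixed spectrum.
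\end{enumerate}

\subsection{The summands}
Let $\cF$ be the set of groups $F$ with $Z\subset F\subset P$, and put
$$W_F=\bigvee_{\N}E^{hF},\qquad W=\bigvee_{F\in\cF}W_F .$$

\begin{lemma}\label{level}
The map $\pi_0E^{hP}\to k$ is onto, $TMF$ is a retract of $E^{hP}$, and $W$ is equivalent to the right hand side of \eqref{split2} or \eqref{split3}, respectively. In these wedges each summand occurs infinitely often up to equivalence.
\end{lemma}
\begin{proof}
Recall from \cite{DFHH} that $TMF=E^{hG}$, and that $\Delta^8$ for $p=2$ and $\Delta^3$ for $p=3$ lift to units of $\pi_*TMF$. This gives the last claim. Let $(\nu,d)$ be $(64,3)$ or $(36,2)$. Then $d=|A/P|$, and the unit has degree $\nu d$. By Hensel's lemma its image in $E_*$ has a unique $d$-th root $\delta\equiv u^{\nu/2}$ mod $\m$. The group $A$ acts on $\delta$ through a faithful character of $A/P$.

By the Leibniz rule, a $P$-invariant unit of $E_*$ survives in the homotopy fixed point spectral sequence as soon as a power with exponent prime to $p$ does. Hence $\delta$ and a primitive $(p^2-1)$-th root of unity $\lambda\in\W(k)$ lift to $\pi_*E^{hP}$. This gives the first claim.

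The spectrum $TMF_0(n)$ is the $G$-fixed point spectrum of a product of copies of $E$, indexed by the cyclic subgroups of order $n$ of $C_0$ (see \cite{DFHH,BO}). In our three cases $A$ permutes these subgroups transitively. For $n=3$ we have $A=SL_2(\F_3)$, and for $n=2$ the group $P$ is transitive on the roots of $X^3-X$. For $n=5$ there are six subgroups, and the order of a stabilizer in $A\subset SL_2(\F_5)$ divides $\gcd(24,20)=4$. Thus each of the spectra in question has the form $E^{hG'}$ with $G'\subset G$ mapping onto the Galois group. The group $F=G'\cap P$ is $P$ for $TMF$, it is $Z$ for $n=2,3$, and it is cyclic of order 4 for $n=5$. Up to conjugacy, all members of $\cF$ arise in this way.

Except for $n=5$ we have $G'/F=G/P$. The classes $\lambda^i\delta^j$ with $0\le i<2$ and $0\le j<d$ define a $G'$-equivariant map $\bigvee_{i,j}\Sigma^{\nu j}E\to\Map(G'/F,E)$. Its matrix $(\psi^g(\lambda^i\delta^j))$ is invertible mod $\m$, by Vandermonde's determinant applied first to $\delta$ and then to $\lambda$. Therefore
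$$E^{hF}\simeq\bigvee_{0\le j<d}\Sigma^{\nu j}(E^{hG'}\vee E^{hG'}).$$
For $n=5$ the classes $1,\lambda$ give $E^{hF}\simeq E^{hG'}\vee E^{hG'}$, and $\delta$ makes this spectrum $\nu$-periodic. In all cases we obtain $W_F\simeq\bigvee_{j\geq0}\Sigma^{\nu j}E^{hG'}$.
\end{proof}

\subsection{Multiplicative classes}
The spaces $BSpin$ and $BString$ are even, and the map $K_0BString\to K_0BSpin$ is onto. For $p=2$ see \cite{KLW}. For $p=3$ the homology spectral sequence of $K(\Z,3)\to BString\to BSpin$ is concentrated in even degrees by \cite{RW}, so the three Hopf algebras form a short exact sequence.

Let $R$ be $E_0$ or a commutative $k$-algebra. A \emph{multiplicative class} on $BString$ over $R$ is an $E_0$-algebra map $\pi_0(E\wedge BString_+)\to R$, and similarly for the other two spaces. These classes form a group under the cup product, and $\SS$ acts on this group.

We have $E^*BSpin=E^*\ps{p_1,p_2,\ldots}$, where $u^{2i}p_i$ restricts on maximal tori to the $i$-th elementary symmetric function of the classes $y_1,y_2,\ldots$. This is classical for $p=3$ and is proved in \cite{L} for $p=2$. Consequently the multiplicative classes on $BSpin$ are
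$$\cl f=\prod_if(y_i),\qquad f\in1+yR\ps y,$$
and $\psi^g\cl f=\cl{\psi^gf}$. Equivalently, $K_0BSpin=\Sym V$ as an algebra with $\G$-action, where $V$ is the continuous dual of $yk\ps y$.

Let $r_U\in E^0BU\langle6\rangle$ be the Witten Thom class divided by the complex Thom class, and let $r=c^*r_U\in E^0BString$. Both classes are multiplicative. The group $G$ fixes $\tau$, and $\theta_\C^g(L)=\psi^g(x)/x$ for a line bundle $L$. Hence $\psi^gr=r\cl{x\bar x/\psi^g(x\bar x)}$ for $g\in G$. In particular $Z$ fixes $r$, and
\begin{equation}\label{Ponr}
\psi^gr\equiv r\,\cl{y/\psi^gy}\mod\m\qquad\text{for }g\in P.
\end{equation}

\begin{lemma}\label{ramified}
Let $\Omega\supset k$ be a field, $a\in\Z$ and $f\in1+y\Omega\ps y$. If $F\in\cF$ fixes $r^a\cl f$, then $|F/Z|$ divides $a$.
\end{lemma}
\begin{proof}
By \eqref{Ponr}, $F$ fixes $y^{-a}f\in\Omega\ls y$. This field is totally ramified of degree $|F/Z|$ over its fixed field.
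\end{proof}

\begin{prop}\label{BString}
We have $E^*BString=E^*\ps{r-1,p_1,p_2,\ldots}$. The class $r$ and suitable unit multiples of the $p_i$ lift to $(E^{hZ})^0BString$.
\end{prop}
\begin{proof}
For $p=2$ the first statement is proved in \cite{LO1} for $TMF_1(3)$, over which $E$ is finite and free. That paper also lifts $r$ to $TMF_0(3)^0BString$ and $a_3^{6i}p_i$ to $TMF_0(3)^{-32i}BSpin$. It remains to note that $\pi_{16}E^{hZ}$ contains a unit \cite{HaS}.

For $p=3$ the lifts exist because $r$ and $u^{2i}p_i$ are $Z$-invariant. By the short exact sequence above, the first statement holds if $r-1$ restricts to a coordinate on the formal group of $K(\Z,3)$. This formal group has dimension one and height one \cite{RW}. So over an algebraically closed field the multiplicative classes on $K(\Z,3)$ form a group $\Z_3$, and we must show that the restriction of $r$ is not a cube. Suppose it is. After enlarging the field, the cube root extends to a multiplicative class $h$ on $BString$, because $K_0K(\Z,3)$ is a zero-dimensional subring of $K_0BString$. The subgroup $C_3\subset P$ can only act trivially on $\Z_3$. Hence $\prod_{g\in C_3}\psi^gh$ and $r$ have the same restriction, and the product is a $P$-invariant class of the form $r\cl f$. This contradicts Lemma \ref{ramified}.
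\end{proof}

Dualizing the proposition gives an isomorphism of algebras
\begin{equation}\label{homology}
K_0BString\cong\Map_{cts}(\Z_p,k)\otimes\Sym V .
\end{equation}
In other words, each multiplicative class over $R$ has a unique expression $r^n\cl f$. The exponent is a continuous function $n:\Spec R\to\Z_p$, and it is constant if $R$ is a domain.

\section{The action of the Morava stabilizer group on $r_U$}
In this section $p=2$ and $g\in\SS$. According to \cite[Theorem 3.8]{LO} there is a unique class $q_0^g\in E^0BSU$ with
\begin{equation}\label{defq}
\psi^g(r_U)=q_0^g\,r_U^{\det(g)},
\end{equation}
and this class is multiplicative. Our aim is to find its characteristic series.

We work with homogeneous Laurent series in $z=\log(x)$ over $E_*[1/2]$. Since $z$ is the rational Chern class, $\psi^g$ acts on them through the coefficients. A prime denotes $d/dz$. The curve $C$ has the invariants
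$$g_2=\tfrac34u_1(u_1^3+8)u^4,\quad g_3=\tfrac18(u_1^6-20u_1^3-8)u^6,\quad\Delta=27(u_1^3-1)^3u^{12}.$$
Let $\sigma$, $\zeta=\sigma'/\sigma$ and $\wp=-\zeta'$ be the associated Weierstrass series, so that $\wp=X+a_1^2/12$ and $\wp'=2Y+a_1X+a_3$. The Serre derivative is the derivation
$$\partial=u^2\Bigl((u_1^3-1)\frac{d}{du_1}-\frac34u_1^2\,u\frac{d}{du}\Bigr).$$
Indeed, substitution shows $\partial g_2=6g_3$, $\partial g_3=g_2^2/3$ and $\partial\Delta=0$.

\begin{thm}\label{q0}
With $\kappa_g$ as in \eqref{kappa}, put
$$Q_g(z)=e^{\kappa_gz^2}\,\psi^g\Bigl(\frac{\sigma(z)}x\Bigr)\Bigl(\frac{\sigma(z)}{x}\Bigr)^{-\det(g)}.$$
Then $q_0^g=\prod_iQ_g(z_i)$, where the $z_i$ are the Chern roots of the universal bundle over $BSU$.
\end{thm}

As $E^0BSU$ embeds in its rational version, the theorem determines $q_0^g$ integrally. Its content is the value of $\kappa_g$, which cannot be read off from the rational form of \eqref{defq} because $c_2$ vanishes on $BU\langle6\rangle$. In \cite[Proposition 3.13]{LO} this constant is hidden in the effect of $\psi^g$ on the Eisenstein series $G_2$, which is not a modular form.

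We will find $\kappa_g$ from an integrality condition, in the spirit of Mazur and Tate \cite{MT}. Two lemmas are needed. Let $\cL=E_*\ls x[1/2]$ be the ring of Laurent series in $x$ with bounded denominators. It is stable under $\psi^g$.

\begin{lemma}\label{independent}
If $a,b\in E_*[1/2]$ and $az+b\zeta\in\cL$, then $a=b=0$.
\end{lemma}
\begin{proof}
Specialize $u$ to $1$ and $u_1$ to an element of $2\W(k)$. The result is an elliptic curve over $\W(k)$ with supersingular reduction. For such a curve, formal integration identifies $H^1_{dR}$ with the Dieudonn\'e module of the formal group, which consists of certain power series over $\W(k)[1/2]$ without constant term, taken modulo the integral ones \cite[Section 5]{Katz}. The rational basis $dz$, $\wp\,dz$ of $H^1_{dR}$ has the integrals $z$ and $-\zeta$. So these two series are linearly independent modulo series with bounded denominators. Thus $a$ and $b$ vanish for all $u_1\in2\W(k)$, and they are zero by the Weierstrass preparation theorem.
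\end{proof}

The next lemma is an explicit form of the fact that $\SS$ preserves the Gauss-Manin connection (compare \cite{GH}).

\begin{lemma}\label{GM}
There is an $\alpha\in E_0[1/2]$ with
$$\psi^g\zeta\equiv\alpha\Bigl(\zeta-\frac{\partial(\psi^g\Delta)}{12\,\psi^g\Delta}\,z\Bigr)\mod\cL .$$
\end{lemma}
\begin{proof}
Let $\partial$ and $\varepsilon=u\,d/du$ act on series in $z$ through the coefficients, and put
$$\nabla=\partial-\zeta\frac d{dz},\qquad\nabla_0=\varepsilon-z\frac d{dz}.$$
The classical formula of Frobenius and Stickelberger \cite{FS} reads $\nabla\wp=2\wp^2-g_2/3$. Differentiation gives $\nabla\wp'=3\wp\wp'$. Hence $\nabla X$ and $\nabla Y$ lie in $\cL$, and so does $\nabla x$, since $Y$ is a unit of $E_*\ls x$. Now $4\partial$ preserves $E_*$, and the chain rule shows that $\nabla$ preserves $\cL$. The same holds for $\nabla_0$, because $\nabla_0x=-x$ by homogeneity.

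A continuous derivation of $E_*[1/2]$ is determined by its values on $u_1$ and $u$. Since $\partial u_1$ is a unit, we can write
$$\psi^g\partial(\psi^g)^{-1}=\alpha\partial+\gamma\varepsilon,\qquad\alpha\in E_0[1/2],\quad\gamma\in E_4[1/2].$$
The left side kills $\psi^g\Delta$, so $\alpha\,\partial(\psi^g\Delta)+12\gamma\,\psi^g\Delta=0$. Moreover, the derivation
$$\psi^g\nabla(\psi^g)^{-1}-\alpha\nabla-\gamma\nabla_0=(-\psi^g\zeta+\alpha\zeta+\gamma z)\frac d{dz}$$
preserves $\cL$. Apply it to $x$ and use that $x'$ is a unit of $E_*\ps x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{q0}]
Rationally, $q_0^g$ has a characteristic series $Q(z)$, and $r_U$ has the characteristic series $\sigma(z)/x$ \cite{AHS}. Two series define the same rational class on $BU\langle6\rangle$ exactly if their quotient has the form $e^{az+\kappa z^2}$, and the factor $e^{az}$ has no effect on $BSU$. By \eqref{defq} we may therefore take for $Q$ the series of the theorem, with an unknown $\kappa\in E_4[1/2]$ in place of $\kappa_g$.

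The value of $q_0^g$ on $(1-L_1)(1-L_2)$ is $Q(z_1+z_2)/(Q(z_1)Q(z_2))$, and this is a unit of $E_*\ps{x_1,x_2}$. Its logarithmic derivative with respect to $z_1$, taken at $z_1=0$, is then integral. Hence $Q'/Q\in\cL$. Since also $x'/x\in\cL$, we get
$$\psi^g\zeta\equiv\det(g)\,\zeta-2\kappa z\mod\cL .$$
Lemmas \ref{independent} and \ref{GM} now give $\alpha=\det(g)$ and $\kappa=\kappa_g$.
\end{proof}

\section{Cannibalistic classes}
For $g\in\G$ the class $\theta^g\in E^0BString$ is defined by $\psi^g\tau=\theta^g\tau$. It depends only on the coset $gG$, so it suffices to consider $g\in\SS$.

\begin{thm}\label{theta}
Let $p=2$ and $g\in\SS$. Then the series between the brackets in \eqref{closed} lies in $1+yE_0\ps y$, and Formula \eqref{closed} holds in $E^0BString$.
\end{thm}
\begin{proof}
The class $\theta^g$ is multiplicative, so $\theta^g=r^n\cl f$ with $n\in\Z_2$ and $f\in1+yE_0\ps y$. Insert this in \eqref{LOformula}. The factor $c^*(q_0^g\theta_\C^g)$ comes from $BSpin$ and can be computed on maximal tori with Theorem \ref{q0}. The uniqueness in \eqref{homology} yields $2n=\det(g)-1$ and
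$$f^2=Q_g(z)Q_g(-z)\frac{\psi^g(x\bar x)}{x\bar x}
=e^{2\kappa_gz^2}\Bigl(\frac{\psi^g\sigma(z)}{\sigma(z)}\Bigr)^2\Bigl(\frac{-x\bar x}{\sigma(z)^2}\Bigr)^{2n}.$$
This series has only one square root with constant term 1.
\end{proof}

For the rest of the paper $p$ is again 2 or 3. Put $B=K_0M$. The Thom isomorphism identifies $B$ with $K_0BString$ as an algebra with $G$-action. By a \emph{point} of a ring we mean a homomorphism $\beta$ to an algebraically closed field $\Omega$. The stabilizer $\{g:\beta\psi^g=\beta\}$ of a point of $B$ acts trivially on $k$ and so lies in $\SS$. The points of $B$ correspond to multiplicative classes $h$, and $g\in\SS$ fixes the point exactly if $\theta^g\,\psi^gh=h$.

For $p=2$ the following result can also be deduced from the splitting of $E^{hU_3}\wedge M$ in \cite{Tok}. We give a direct proof.

\begin{prop}\label{free}
The group $U_3$ acts freely on the points of $B$. In particular, all stabilizers in $\G$ are finite.
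\end{prop}
\begin{proof}
Let $1\ne g\in U_3$. In the variable $t=ux$ we have $\psi^gt\equiv t+at^{n+1}+\cdots$ mod $\m$, with $a\neq0$ and $n=p^j-1$ for some $j\ge3$. Suppose that $\theta^g\psi^gh=h$. We evaluate this equation on the $U\langle6\rangle$-bundle $\xi=(1-L_1)(1-L_2)(1-L_3)$ over $(\C P^\infty)^3$. The definition of $r_U$ gives $\theta^g(\xi)=\theta_\C^g(\xi)\,\psi^g(r_U(\xi))/r_U(\xi)$. Hence
$$\theta^g_\C(\xi)=w/\psi^gw,\qquad w=r_U(\xi)h(\xi)\in\Omega\ps{t_1,t_2,t_3}^\times .$$
The right side is $1$ modulo terms of degree $n+1$. The left side is
$$1+a\sum_{I\subset\{1,2,3\}}(-1)^{|I|}\Bigl(\sum_{i\in I}t_i\Bigr)^n+\text{higher terms}.$$
Here $t_1t_2^pt_3^{n-p-1}$ has the coefficient $-a\,n!/(p!\,(n-p-1)!)$. This is nonzero by Lucas' theorem, as all $p$-adic digits of $n$ equal $p-1$. We have reached a contradiction.
\end{proof}

Let $\n$ be the kernel of the map $B\to k$ given by $\tau$, that is, by the class $h=1$.

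\begin{cor}\label{stabn}
The stabilizer of the ideal $\n$ in $\G$ is $G$, and $U_3\cap G=1$.
\end{cor}
\begin{proof}
The stabilizer contains $G$. Its intersection with $\SS$ fixes a point, so it is finite and meets $U_3$ trivially. Now use the maximality of $G$.
\end{proof}

\section{A section of the Witten orientation}

\begin{thm}\label{section}
There is a unital map $s:TMF\to M$ with $\tau s\simeq\mathrm{id}$.
\end{thm}

The proof occupies this section. We first construct maps from $E^{hH}$ to $M$ for open subgroups $H$, and then pass to finite subgroups.

\subsection{Norms and transfers}
Let a finite group $\Gamma$ act on a commutative $\F_p$-algebra $\Lambda$. Call a set $\cH$ of subgroups \emph{sufficient} if, for every point of $\Lambda$, a Sylow $p$-subgroup of its stabilizer is conjugate to a subgroup of a member of $\cH$. The first lemma is a form of a known result on relative trace ideals \cite{Fl}. The second uses multiplicative norms in the way the Evens norm is used in group cohomology.

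\begin{lemma}\label{trace}
If $\cH$ is sufficient, there are $c_H\in\Lambda^H$ with $\sum_{H\in\cH}\tr_H^\Gamma(c_H)=1$.
\end{lemma}
\begin{proof}
Sums of this form make up an ideal of $\Lambda^\Gamma$. Suppose it is proper. As $\Lambda$ is integral over $\Lambda^\Gamma$, the ideal is killed by a point $\beta:\Lambda\to\Omega$. Let $I$ be the stabilizer of $\beta$. After translating $\beta$ we may assume that some $H\in\cH$ contains a Sylow $p$-subgroup of $I$. The maps $\beta\gamma$ for $\gamma\in I\backslash\Gamma$ extend to distinct $\Omega$-algebra maps $\Omega\otimes_{\F_p}\Lambda\to\Omega$. So there is an element $b\in\Omega\otimes\Lambda$ with $\beta\gamma(b)=1$ for $\gamma\in IH$ and $\beta\gamma(b)=0$ otherwise. The element $c=\prod_{h\in H}hb\in\Omega\otimes\Lambda^H$ has the same values. Hence $\beta(\tr_H^\Gamma c)=[I:I\cap H]\neq0$, a contradiction.
\end{proof}

\begin{lemma}\label{norm}
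Let $\Gamma$ act on an $E_\infty$-ring $R$, and let $\pi_0R\to\Lambda$ be an equivariant surjection of rings. Let $q$ be the order of a Sylow $p$-subgroup of $\Gamma$.
\begin{enumerate}
\item For $H\subset\Gamma$ and $c\in\Lambda^H$, the power $c^q$ lifts to $\pi_0R^{hH}$.
\item If $\cH$ is sufficient, there are $e_H\in\pi_0R^{hH}$ such that $\sum_{H\in\cH}\tr_H^\Gamma(e_H)\in\pi_0R^{h\Gamma}$ maps to $1\in\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $H_p$ be a Sylow $p$-subgroup of $H$. The $E_\infty$-structure provides a norm map $\pi_0R\to\pi_0R^{hH_p}$ which lifts $b\mapsto\prod_{h\in H_p}hb$. Apply it to a lift of $c^{q/|H_p|}$ and transfer the result to $H$. We obtain a lift of $[H:H_p]\,c^q$, and the index is prime to $p$. For (2), raise the equation of Lemma \ref{trace} to the $q$-th power and lift the elements $c_H^q$.
\end{proof}

We want to apply this to $R=E^{hU_j}\wedge M$ and $\Lambda=B^{U_j}$. The ring $B$ is integral over $B^{U_j}$, and $U_j$ acts transitively on the primes of $B$ above a given prime and on the points of $B$ above a given point. This is \cite[V, \S2.2]{Bou} for finite groups, and the profinite case follows by compactness. In particular, the stabilizers in $\G/U_j$ of the points of $B^{U_j}$ are the images of the stabilizers of the points of $B$.

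\begin{lemma}\label{onto}
For $j\ge3$ the map $\pi_0(E^{hU_j}\wedge M)\to B^{U_j}$ is surjective.
\end{lemma}
\begin{proof}
For $l\ge j$ the group $U_j/U_l$ acts freely on the points of $B^{U_l}$ by Proposition \ref{free}. By Lemma \ref{trace} this ring has an element of trace 1. So every module over it with a compatible action of $U_j/U_l$ has no higher cohomology. Passing to the colimit, the same holds for $B$-modules with a compatible discrete action of $U_j$. This applies to the quotients of the $\m$-adic filtration of $\pi_t(E\wedge M)$. By completeness, $H^s_{cts}(U_j,\pi_t(E\wedge M))$ vanishes for $s>0$, and for $s=t=0$ it maps onto $B^{U_j}$. By Shapiro's lemma and \cite{BH}, these groups form the $E_2$-term of the $K(2)$-local $E$-based Adams spectral sequence of $E^{hU_j}\wedge M$. That spectral sequence converges \cite[Appendix A]{DH}, and we have just seen that it is concentrated on the zero line.
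\end{proof}

Let $H\subset\G$ be open and let $e\in\pi_0(E^{hH}\wedge M)$ have the image $\bar e\in B^H$. Multiplication by $e$ and the transfer $E^{hH}\to S^0$ define a map
$$s_e:E^{hH}\xrightarrow{\ e\ }E^{hH}\wedge M\xrightarrow{\tr\wedge1}M .$$
The Hurewicz image of $e$ in $K_0(E^{hH}\wedge M)=\Map(\G/H,B)$ is the function $g\mapsto\psi^g\bar e$, and the transfer sums over $\G/H$. Hence
\begin{equation}\label{se}
(s_e)_*f=\sum_{g\in\G/H}f(g)\,\psi^g\bar e\qquad\text{for }f\in\Map(\G/H,k).
\end{equation}

\begin{lemma}\label{unital}
For each $l\ge3$ there is a unital map $E^{hU_lP}\to M$.
\end{lemma}
\begin{proof}
The stabilizers of the points of $B$ are finite subgroups of $\SS$, so their Sylow $p$-subgroups are conjugate into $P$. Thus $\{U_lP/U_l\}$ is sufficient for the action of $\G/U_l$ on $B^{U_l}$. Lemmas \ref{norm} and \ref{onto} give $e\in\pi_0(E^{hU_lP}\wedge M)$ whose transfer $\tr(e)\in\pi_0M$ maps to $1\in B$. Multiplication by $\tr(e)$ is the identity of $K_0M$, so $\tr(e)$ is a unit. The map $\tr(e)^{-1}s_e$ is unital.
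\end{proof}

\subsection{The passage to finite subgroups}

\begin{lemma}\label{ML}
For each finite $F\subset\G$ there is a $j\ge3$ with the following property. For every map $f:E^{hU_jF}\to M$ there is a map $E^{hF}\to M$ which agrees with $f$ on $E^{hU_3F}$.
\end{lemma}
\begin{proof}
Put $O_i=\G/U_iF$ and $D_i=E^{hU_iF}$, and fix $i\geq3$. As $O_i$ is finite, there is a $j\ge i$ such that for all subgroups $P'\subset P$ and all $l\ge j$ the fixed point sets $O_j^{P'}$ and $O_l^{P'}$ have the same image in $O_i$. Let $l\geq j$. Working orbit by orbit, we find a $P$-equivariant map $\varphi:O_j\to O_l$ over $O_i$. It is equivariant for $H=U_lP$, since $U_l$ acts trivially on these sets.

For $a\le l$ the Galois property gives equivariant equivalences $E^{hU_l}\wedge D_a\simeq\Map(O_a,E^{hU_l})$, compatibly in $a$. Hence
$$E^{hH}\wedge D_a\simeq\Map(O_a,E^{hU_l})^{hH/U_l},$$
and $\varphi$ induces a map $\varphi^*:E^{hH}\wedge D_l\to E^{hH}\wedge D_j$ under $E^{hH}\wedge D_i$. Let $\rho:E^{hH}\to M$ be unital, as in Lemma \ref{unital}. For any $f:D_j\to M$ the composite
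$$D_l\lra E^{hH}\wedge D_l\xrightarrow{\ \varphi^*\ }E^{hH}\wedge D_j\xrightarrow{\rho\wedge f}M\wedge M\lra M$$
agrees with $f$ on $D_i$.

So $[D_j,M]$ and $[D_l,M]$ have the same image in $[D_i,M]$ for all $l\geq j$. This is the Mittag-Leffler condition, and it implies that every element of this image lifts to $\lim_l[D_l,M]$. By the Milnor sequence it lifts further to $[E^{hF},M]$. The case $i=3$ is the claim.
\end{proof}

Together with Lemma \ref{unital} this gives the following.

\begin{cor}\label{unitalP}
There is a unital map $E^{hP}\to M$.
\end{cor}

\begin{prop}\label{maps}
Let $\p\subset B$ be a prime ideal whose stabilizer $F\subset\G$ is finite. Then there are a group $H=U_jF$, an element $c\in B^H\setminus\p$ and a power $q$ of $p$ with the following property. For each $b\in B^H$ there is a map $s:E^{hF}\to M$ such that
$$s_*f\equiv f(1)\,(bc)^q\mod\p$$
for all $U_3$-invariant $f\in K_0E^{hF}$.
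\end{prop}
\begin{proof}
Take $j$ from Lemma \ref{ML}. For $g\in\G$ consider the prime $\p_g=\{a\in B^{U_j}:\psi^ga\in\p\}$. Since $U_j$ is transitive on the primes above $\p_1$, we have $\p_g=\p_1$ exactly for $g\in H$. The $\p_g$ form an orbit of a finite group, so none is properly contained in another. Hence there is a $c_0\notin\p_1$ which lies in $\p_g$ for all $g\notin H$. Put $c=\prod_{h\in H/U_j}\psi^hc_0$. Then $c\notin\p$, while $\psi^gc\in\p$ for $g\notin H$.

Let $q$ be the order of a Sylow $p$-subgroup of $\G/U_j$. By Lemmas \ref{norm} and \ref{onto}, $(bc)^q$ lifts to some $e\in\pi_0(E^{hH}\wedge M)$. Modulo $\p$ only the trivial coset contributes to \eqref{se}. Finally, Lemma \ref{ML} provides a map $s$ which agrees with $s_e$ on $E^{hU_3F}$.
\end{proof}

\begin{lemma}\label{detect}
Let $F\subset G$ and let $D$ be a wedge of copies of $E^{hF}$, so that $K_0D=\Map_{cts}(\G/F,\bigoplus k)$. Suppose that $\phi:D\to D$ satisfies $(\phi_*f)(1)=f(1)$ for all $U_3$-invariant $f$. Then $\phi$ is an equivalence.
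\end{lemma}
\begin{proof}
Since $\phi_*$ is $\G$-equivariant and $U_3$ is normal, $\phi_*$ is the identity on the $U_3$-invariants. A nonzero discrete $k[U_3]$-module has nonzero invariants, because $U_3$ is a pro-$p$ group. So $\phi_*$ is injective. By Corollary \ref{stabn}, $U_3$ acts freely on $\G/F$, and thus $K_0D$ is an injective discrete $k[U_3]$-module. The image of $\phi_*$ therefore has a complement. The complement has no invariants and must vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{section}]
Apply Proposition \ref{maps} to $\n$, whose stabilizer is $G$, and take $b=c^{p^2-2}$. Then $bc\equiv1$ mod $\n$. We obtain $s_1:TMF\to M$ for which $\tau s_1$ is an equivalence by Lemma \ref{detect}. So $s_2=s_1(\tau s_1)^{-1}$ is a section. Let $\rho:TMF\to E^{hP}\to M$ be the unital map given by Corollary \ref{unitalP}. Then $s=\rho+s_2(1-\tau\rho)$ is a unital section.
\end{proof}

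\section{The splitting of string bordism}

\begin{thm}\label{split}
There are equivalences \eqref{split2} for $p=2$ and \eqref{split3} for $p=3$ under which $\tau$ is the projection onto the summand $TMF$ with $n=0$. At both primes $M\simeq TMF\wedge BString_+$.
\end{thm}

Let $M'$ be the fiber of $\tau$, so that $M\simeq TMF\vee M'$. We will show that $M'$ and $W$ are retracts of each other.

\subsection{The action of $P$ on $E\wedge M$}
Put $N=E\wedge M$. This is an $E_\infty$-ring with $\pi_0N/\m=B$, and $N^{hF}=E^{hF}\wedge M$ for finite $F$. By \eqref{Ponr} and \eqref{homology}, the group $Z$ acts trivially on $B$.

\begin{lemma}\label{Zonto}
The map $\pi_0N^{hZ}\to B$ is surjective.
\end{lemma}
\begin{proof}
Multiply $\tau$ by all monomials in the lifted generators of Proposition \ref{BString}. These classes define a $Z$-equivariant $E$-module map from $N$ to a product $\Pi$ of copies of $E$, and $B\to\pi_0\Pi/\m=\prod k$ is injective. Extend a basis of $B$ to a vector space basis of $\prod k$. By the first part of Lemma \ref{level}, all its members lift to $\pi_0\Pi^{hZ}$. The lifts define an equivariant map $\bigvee E\to\Pi$, which is bijective mod $\m$ and so is an equivalence. Now project from $\Pi$ onto the summands which belong to the basis of $B$. The resulting map $N\to\bigvee E$ is again an equivariant equivalence, and for its target the claim is clear.
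\end{proof}

By \eqref{Ponr}, the group $P$ does not change the exponent of a class $r^n\cl f$. The conditions $n\equiv a$ mod $m$, for $0\le a<m$, thus define $P$-invariant idempotents of $B$. They lift uniquely to $\pi_0N$. We obtain decompositions $B=\prod_aB_a$ and $N=\prod_aN_a$ of rings and of $E_\infty$-rings with $P$-action. The next lemma follows the method of twisted monoid rings of Hill, Hopkins and Ravenel \cite{HHR}.

\begin{lemma}\label{perm}
Let $F\in\cF$ and suppose that $|F/Z|$ divides $a$. Then $B_a$ has a countable basis which is permuted by $F$, and there is an $F$-equivariant equivalence of $E$-modules
$$\bigvee_bF_+\wedge_{F_b}E\xrightarrow{\ \simeq\ }N_a .$$
Here $b$ runs through representatives of the orbits in the basis, $F_b\in\cF$ is the stabilizer of $b$, and the generator of the summand of $b$ reduces to $b$. In particular $N_a^{hF}\simeq\bigvee_bE^{hF_b}$.
\end{lemma}
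\begin{proof}
Put $d=|F/Z|$ and $r_F=\prod_{g\in F/Z}\psi^gr$. This class is $F$-invariant and differs from $r^d$ by a class from $BSpin$. Hence the multiplicative classes with exponent $n\equiv a$ mod $m$ can be written uniquely as $r_F^{n/d}\cl f$, and in this form $F$ acts only on $f$. This means that
$$B_a\cong\Map_{cts}(a+m\Z_p,k)\otimes\Sym V$$
equivariantly, with trivial action on the first factor. That factor has a countable basis consisting of idempotents.

The functions $X^i/(X^m-X)^j$ with $0\le i<m$ and $j\ge1$ have the $y$-adic valuations $mj-i$, so they form a topological basis of $yk\ps y$. The denominators are $P$-invariant. The polynomials of degree less than $m$ are the functions on $\F_m$, and so they form the regular representation of $P/Z$. Therefore $V$ has a basis which is freely permuted by $P/Z$.

As a basis of $B_a$ take the products $b=\epsilon\mu$ of one of the idempotents $\epsilon$ with a monomial $\mu$ in the basis of $V$. Since the variables are permuted freely, there is a monomial $\mu'$ with $b=\prod_{g\in F_b/Z}\psi^g(\epsilon\mu')$. Lift $\epsilon\mu'$ to $\pi_0N_a^{hZ}$ by Lemma \ref{Zonto} and take the norm for the group $F_b/Z$. The result is a lift of $b$ to $\pi_0N_a^{hF_b}$. These lifts define the required map, and it is bijective mod $\m$.
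\end{proof}

\begin{prop}\label{upper}
The spectrum $E^{hP}\wedge M$ is a retract of $W$.
\end{prop}
\begin{proof}
Fix $a$ and let $\cH$ be the set of subgroups of $P/Z$ whose order divides $a$. A point of $B_a$ has the form $r_P^{n'}r^a\cl f$ with $n'\in\Z_p$. As $r_P$ is invariant, Lemma \ref{ramified} shows that the stabilizer of the point in $P/Z$ belongs to $\cH$. So $\cH$ is sufficient. By Lemma \ref{Zonto} we may apply Lemma \ref{norm} to $N_a^{hZ}$. Thus the image of the sum of the transfers
$$\bigvee_{F/Z\in\cH}N_a^{hF}\lra N_a^{hP}$$
contains an element which reduces to $1\in B_a$. Multiplication by this element is an equivariant equivalence of $N_a$, so the element is a unit. The transfers are maps of $N_a^{hP}$-modules, and hence their sum has a section. Its source is a retract of $W$ by Lemma \ref{perm}. Now sum over $a$.
\end{proof}

\subsection{The multiplicities}
To produce infinitely many summands $E^{hF}$ we use a curve in $\Spec B$ in place of the closed point $\n$. A cusp at $\n$ makes it easy to control the symmetries of the curve.

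\begin{lemma}\label{cusp}
For each $F\in\cF$ there is an $F$-invariant map of $k$-algebras $\ell:B\to k[t]$ with image $k[t^2,t^3]$ which factors through $K_0BSpin$, such that its kernel $\p$ is contained in $\n$ and has the stabilizer $F$ in $\G$.
\end{lemma}
\begin{proof}
The group $G/Z$ acts faithfully on the field $L=k\ls y$. For $g\in G\setminus F$ and $\lambda\in k$, the solutions of $\psi^gv=\lambda v$ in $L^F$ form an $L^G$-subspace. It is proper: otherwise $v=1$ would give $\lambda=1$, and $g$ would fix $L^F$. As $L^G$ is infinite, some $v\in L^F$ avoids these finitely many subspaces. After multiplication by an element of $L^G$ we have $v\in yk\ps y$. The stabilizer of the line $kv$ in $G$ is then $F$.

Let $\ell$ be the multiplicative class $\cl{1+t^2v+t^3v^2}$. It is $F$-invariant, and its image is $k[t^2,t^3]$ because $v$ and $v^2$ are linearly independent over $k$. The only singular point of the curve $\Spec B/\p$ is the cusp $t=0$, which is $\n$. So an element $g\in\G$ which stabilizes $\p$ also stabilizes $\n$, and $g\in G$ by Corollary \ref{stabn}. The group $G$ acts semilinearly on the affine space $\Spec\Sym V$, which contains the curve and has the cusp as its origin. Thus $g$ preserves the tangent line at the cusp. This line is $kv$, and we conclude that $g\in F$.
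\end{proof}

\begin{prop}\label{lower}
For each $F\in\cF$ the spectrum $W_F$ is a retract of $M'$.
\end{prop}
\begin{proof}
Take $\ell$ and $\p$ from Lemma \ref{cusp}, and $H$, $c$ and $q$ from Proposition \ref{maps}. Since $B$ is integral over $B^H$, there is a $b\in B^H$ for which $\ell(b)$ is not constant. Since $k\subset B^H$, we may subtract a constant and assume $b\in\n$. Proposition \ref{maps}, applied to $b^i$ for $i\geq1$, gives maps $s_i:E^{hF}\to M$. Let $\iota:W_F\to M$ be their sum.

The polynomials $\ell(b^ic)^q$ are nonzero and have distinct degrees. So there is a $k$-linear map $\pi:k[t]\to\bigoplus_{i\geq1}k$ which takes them to the standard basis. The linear map $\pi\ell$ is $F$-invariant and factors through the factor $B_0$ of $B$. Its values lift to $\pi_0W_F$ by Lemma \ref{level}. By Lemma \ref{perm} with $a=0$, it is therefore the reduction of an equivariant $E$-module map $N\to N_0\to\bigvee_{i}E$. Passing to fixed points gives a map
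$$\chi:M\lra N^{hF}\lra W_F\qquad\text{with}\qquad(\chi_*w)(1)=\pi\ell(w)\quad\text{for }w\in B.$$
For a $U_3$-invariant element $f=(f_i)$ of $K_0W_F$ we have
$$\iota_*f\equiv\sum_if_i(1)\,(b^ic)^q\mod\p .$$
This shows $(\chi_*\iota_*f)(1)=f(1)$. It also shows $\iota_*f\in\n$, that is, $(\tau_*\iota_*f)(1)=0$. By equivariance, $\tau_*\iota_*$ vanishes on the $U_3$-invariants. Let $s$ be a section of $\tau$. Then $(1-s\tau)\iota$ factors through $M'$ and has the same effect as $\iota$ on the $U_3$-invariants. By Lemma \ref{detect}, the composite $\chi(1-s\tau)\iota$ is an equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{split}]
We use the Eilenberg swindle, in the form known as Pe\l czy\'nski's decomposition method. Suppose that $D$ is a retract of $W$ and that each $W_F$ is a retract of $D$. From $W_F\vee W_F\simeq W_F$ we get $D\vee W_F\simeq D$ for each of the finitely many $F$, and so $D\vee W\simeq D$. On the other hand, if $W\simeq D\vee D'$, then
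$$W\simeq\bigvee_\N(D\vee D')\simeq D\vee W.$$
Hence $D\simeq W$.

In the sequence
$$W_F,\quad M',\quad M,\quad TMF\wedge M,\quad E^{hP}\wedge M,\quad W$$
each spectrum is a retract of the next. The first step is Proposition \ref{lower}, the next two follow from the unital section of Theorem \ref{section}, and the last two are Lemma \ref{level} and Proposition \ref{upper}. Therefore $M'$, $M$ and $TMF\wedge M$ are all equivalent to $W$. The Thom isomorphism identifies the last of these with $TMF\wedge BString_+$. By Lemma \ref{level}, $W$ is also equivalent to the right hand side of \eqref{split2} or \eqref{split3} with the first summand omitted. So $M\simeq TMF\vee M'$ has the stated form.
\end{proof}

\begin{remark}
At the prime 2, no suspension of $TMF_1(3)$ or of $TMF(3)$ is a retract of $M$. These are fixed point spectra for groups which do not contain $-1$, so $Z$ acts nontrivially on their $K$-homology, whereas it acts trivially on $B$.
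\end{remark}

\begin{thebibliography}{DFHH14}
\bibitem[ABP67]{ABP} D.~W. Anderson, E.~H. Brown and F.~P. Peterson, \emph{The structure of the Spin cobordism ring}, Ann. of Math. 86 (1967).
\bibitem[AHR10]{AHR} M.~Ando, M.~J. Hopkins and C.~Rezk, \emph{Multiplicative orientations of $KO$-theory and of the spectrum of topological modular forms}, preprint, 2010.
\bibitem[AHS01]{AHS} M.~Ando, M.~J. Hopkins and N.~P. Strickland, \emph{Elliptic spectra, the Witten genus and the theorem of the cube}, Invent. Math. 146 (2001).
\bibitem[BH16]{BH} T.~Barthel and D.~Heard, \emph{The $E_2$-term of the $K(n)$-local $E_n$-Adams spectral sequence}, Topology Appl. 206 (2016).
\bibitem[BO16]{BO} M.~Behrens and K.~Ormsby, \emph{On the homotopy of $Q(3)$ and $Q(5)$ at the prime 2}, Algebr. Geom. Topol. 16 (2016).
\bibitem[Bou89]{Bou} N.~Bourbaki, \emph{Commutative algebra, Chapters 1--7}, Springer, 1989.
\bibitem[Dev19]{Dev1} S.~K. Devalapurkar, \emph{The Ando-Hopkins-Rezk orientation is surjective}, arXiv:1911.10534.
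\bibitem[Dev20]{Dev2} S.~K. Devalapurkar, \emph{Higher chromatic Thom spectra via unstable homotopy theory}, arXiv:2004.08951.
\bibitem[DFHH14]{DFHH} C.~L. Douglas, J.~Francis, A.~G. Henriques and M.~A. Hill (eds.), \emph{Topological modular forms}, Math. Surveys Monogr. 201, 2014.
\bibitem[DH04]{DH} E.~S. Devinatz and M.~J. Hopkins, \emph{Homotopy fixed point spectra for closed subgroups of the Morava stabilizer groups}, Topology 43 (2004).
\bibitem[Fle99]{Fl} P.~Fleischmann, \emph{Relative trace ideals and Cohen-Macaulay quotients of modular invariant rings}, Progr. Math. 173, Birkh\"auser, 1999.
\bibitem[FS82]{FS} G.~Frobenius and L.~Stickelberger, \emph{Ueber die Differentiation der elliptischen Functionen nach den Perioden und Invarianten}, J. Reine Angew. Math. 92 (1882).
\bibitem[GH94]{GH} B.~H. Gross and M.~J. Hopkins, \emph{Equivariant vector bundles on the Lubin-Tate moduli space}, Contemp. Math. 158 (1994).
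\bibitem[Hew95]{Hew} T.~Hewett, \emph{Finite subgroups of division algebras over local fields}, J. Algebra 173 (1995).
\bibitem[HHR16]{HHR} M.~A. Hill, M.~J. Hopkins and D.~C. Ravenel, \emph{On the nonexistence of elements of Kervaire invariant one}, Ann. of Math. 184 (2016).
\bibitem[Hov08]{Hov} M.~Hovey, \emph{The homotopy of $MString$ and $MU\langle6\rangle$ at large primes}, Algebr. Geom. Topol. 8 (2008).
\bibitem[HR95]{HR} M.~Hovey and D.~C. Ravenel, \emph{The 7-connected cobordism ring at $p=3$}, Trans. Amer. Math. Soc. 347 (1995).
\bibitem[HS96]{HSa} M.~Hovey and H.~Sadofsky, \emph{Tate cohomology lowers chromatic Bousfield classes}, Proc. Amer. Math. Soc. 124 (1996).
\bibitem[HS99]{HSt} M.~Hovey and N.~P. Strickland, \emph{Morava $K$-theories and localisation}, Mem. Amer. Math. Soc. 139 (1999), no.~666.
\bibitem[HS20]{HaS} J.~Hahn and X.~D. Shi, \emph{Real orientations of Lubin-Tate spectra}, Invent. Math. 221 (2020).
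\bibitem[Kat81]{Katz} N.~M. Katz, \emph{Crystalline cohomology, Dieudonn\'e modules, and Jacobi sums}, in: Automorphic forms, representation theory and arithmetic (Bombay, 1979), Springer, 1981.
\bibitem[KLW04]{KLW} N.~Kitchloo, G.~Laures and W.~S. Wilson, \emph{The Morava $K$-theory of spaces related to $BO$}, Adv. Math. 189 (2004).
\bibitem[Lau16]{L} G.~Laures, \emph{Characteristic classes in $TMF$ of level $\Gamma_1(3)$}, Trans. Amer. Math. Soc. 368 (2016).
\bibitem[LO16]{LO1} G.~Laures and M.~Olbermann, \emph{$TMF_0(3)$-characteristic classes for string bundles}, Math. Z. 282 (2016), arXiv:1403.7301.
\bibitem[LO17]{LO} G.~Laures and M.~Olbermann, \emph{Cannibalistic classes of string bundles}, arXiv:1701.01287.
\bibitem[LS19]{LS} G.~Laures and B.~Schuster, \emph{Towards a splitting of the $K(2)$-local string bordism spectrum}, Proc. Amer. Math. Soc. 147 (2019), arXiv:1710.03427.
\bibitem[Rog08]{Rog} J.~Rognes, \emph{Galois extensions of structured ring spectra}, Mem. Amer. Math. Soc. 192 (2008), no.~898.
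\bibitem[RW80]{RW} D.~C. Ravenel and W.~S. Wilson, \emph{The Morava $K$-theories of Eilenberg-MacLane spaces and the Conner-Floyd conjecture}, Amer. J. Math. 102 (1980).
\bibitem[Tok24]{Tok} L.~Tokic, \emph{$K(2)$-local splittings of finite Galois extensions of $MU\langle6\rangle$ and $MString$}, arXiv:2411.16280.
\end{thebibliography}

\end{document}
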